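\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{remintro}[thmintro]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{subsection}

\begin{document}
\title{{\bf Suslin matrices and the equations of affine surfaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}
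\maketitle

\begin{abstract}
We prove that, over an algebraically closed field, every local complete intersection surface in $\A^n$ is the set of common zeros of $n-2$ polynomials. In particular, every smooth complex affine surface is a set-theoretic complete intersection in each of its embeddings in affine space. This answers a question of Murthy in dimension $2$. The main ingredient is an explicit family of symmetric matrices on the quadric $Q_3$. It produces a multiple structure on the zero section of the vector bundle on $Q_4$ clutched by the Suslin matrix, and this multiple structure alters normal bundles by arbitrary zero-cycles.
\end{abstract}

\begin{footnotesize}
\setcounter{tocdepth}{1}
\tableofcontents
\end{footnotesize}

\section{Introduction}
A closed subscheme $V\subset\A^n$ of pure codimension $c$ is a \emph{set-theoretic complete intersection} if its underlying set can be defined by $c$ equations. An old question of M.~P. Murthy asks whether every local complete intersection has this property; see \cite{Forster,LyuSurvey} for its history. For curves the answer has been known to be positive since the 1970s, by work of Ferrand and Szpiro for $n=3$ \cite{Ferrand,Szpiro} and of Mohan Kumar for all $n$ \cite{MK}. This paper treats surfaces.

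To explain the difficulty, we recall the method used for curves. By a theorem of Boraty\'nski \cite{Boratynski}, it is enough to find a local complete intersection $V'$, with the same support as $V$, whose conormal bundle is trivial. Ferrand's construction doubles $V$ in the direction of a line bundle $L$, and changes a conormal bundle $F\oplus L$ into $F\oplus L^{\otimes2}$. On a curve, one such step suffices. On a surface, these steps change the second Chern class only by products of divisor classes, and such products may account for a very small part of the group of zero-cycles \cite{Mumford}. In codimension $2$, the required splitting is itself obstructed by the zero-cycle $c_1(V)^2$.

The known results for surfaces, due to Bloch--Murthy--Szpiro, Lyubeznik and Murthy \cite{BMS,Lyu,Murthy}, hold under hypotheses that control these zero-cycles: the base field is $\overline{\mathbb F}_p$, or the Chern classes satisfy extra conditions, or the characteristic is positive and the codimension is at least $4$. To our knowledge, the question was open for smooth complex surfaces in $\A^n$ for each $n\geq4$, the best general bound being Lyubeznik's $n-1$ equations \cite{Lyu}. Our main result is the following.

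\begin{thmintro}[See Theorem \ref{thm:main}]
\label{thmintro:main}
Let $k$ be an algebraically closed field. Every local complete intersection $V\subset\A^n_k$ of pure dimension $2$ is a set-theoretic complete intersection. If $k$ has characteristic $0$ and $I$ is the ideal of $V$, then the equations can be chosen so that
\[
I^{72}\subset(f_1,\ldots,f_{n-2})\subset I.
\]
\end{thmintro}

In codimension at least $3$ there is a more precise statement, which does not require the ambient variety to be an affine space.

\begin{thmintro}[See Theorem \ref{thm:prescribe}]
\label{thmintro:prescribe}
Let $V$ be a local complete intersection of pure dimension $2$ and codimension $c\geq3$ in a Cohen--Macaulay affine scheme of finite type over $k$. Every vector bundle of rank $c$ on $V$ is the restriction of the conormal bundle of a local complete intersection $V'\supset V$ with the same support as $V$.
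\end{thmintro}

Our approach has a parallel in the construction of the $\mathbf{KO}$-degree map by Asok and Fasel \cite{AF}. Suslin's matrices $\alpha_n$ \cite{SuslinFree} give generators for the K-theory of the split affine quadrics. Asok and Fasel lift these generators to Hermitian K-theory by writing down, on the quadrics themselves, matrices that carry the required extra structure. We consider a different extra structure, namely a thickening of the zero section. The matrix $\alpha_2$ clutches a bundle $E$ of rank $2$ on the quadric
\[
Q_4=\{x_1y_1+x_2y_2=z(1-z)\},
\]
and every class in $SK_0$ of an affine surface is a pullback of $[E]-2$. It is therefore enough to work over $Q_4$.

\begin{thmintro}[See Theorem \ref{thm:universal}]
\label{thmintro:universal}
Set $m=9$ in characteristic $0$, and $m=p^2$ in characteristic $p>0$. The zero section of $\Spec\Sym E$ supports a local complete intersection, flat of degree $m$ over $Q_4$, whose conormal bundle has class $2+m([E]-2)$ along the zero section and whose generic fiber has embedding dimension $1$.
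\end{thmintro}

The proof begins with a family of base point free pencils of binary forms in the fibers of $E$. In characteristic $p$, Frobenius supplies one. In characteristic $0$ we construct a family of pencils of cubics. The key point is that a certain map from $Q_3=SL_2$ to the variety of invertible Hankel matrices extends to $\A^4$. We then add terms of lower order, using a classical pencil of plane cubics with a single base point. This makes the generic fiber curvilinear, so that the resulting thickening can be glued to those of Ferrand. The gluing is what allows us to reach codimensions $2$ and $3$.

\begin{remintro}
The use of $Q_4$ as a universal space for ideals with generators modulo their square goes back to Mohan Kumar and Nori, and the gluing arguments by clearing denominators are in the spirit of \cite{Quillen}. We do not settle Murthy's question in dimension $\geq3$, or over fields that are not algebraically closed.
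\end{remintro}

\subsubsection*{Notation/Conventions}
We fix an algebraically closed field $k$. We put $q=3$ if $k$ has characteristic $0$ and $q=p$ if $k$ has characteristic $p>0$, and we set $m=q^2$. Note that $m-1$ is invertible in $k$.

Rings are commutative and noetherian, and projective modules are finitely generated of constant rank. An ideal is \emph{lci of codimension $c$} if its localization at each prime containing it is generated by a regular sequence of length $c$. A \emph{surface algebra} is a finitely generated Cohen--Macaulay $k$-algebra of pure dimension $2$; it need not be reduced. The subgroup $SK_0(R)\subset K_0(R)$ consists of the classes of rank $0$ with trivial determinant. Tensor powers of an invertible module $L$ are written $L^j$.

Reduction modulo a nilpotent ideal is a bijection on isomorphism classes of projective modules. We use this without comment to identify projective modules, and $K_0$-groups, for different scheme structures on the same affine set.

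\section{Thickenings and zero-cycles}
\label{s:prelim}
This section collects the results on projective modules that we need. We then introduce thickenings of the zero section of a vector bundle, and recall how zero-cycles on surfaces arise from maps to $Q_4$.

\subsection{Recollections on projective modules}
\begin{thm}
\label{thm:classical}
The following statements hold.
\begin{enumerate}[noitemsep,topsep=1pt]
\item \textup{(Serre \cite{Serre})} Over a ring of dimension $d$, a projective module of rank $>d$ has a free direct summand of rank $1$.
\item \textup{(Suslin \cite{SuslinCancel}; see also \cite{MS})} Over a finitely generated $k$-algebra of dimension $2$, stably isomorphic projective modules of rank $\geq2$ are isomorphic.
\item \textup{(Boraty\'nski \cite{Boratynski}; see also \cite[\S2]{Murthy})} Let $I$ be an ideal in a polynomial ring $A$ over $k$. If $I=(a_1,\ldots,a_c)+I^2$, then $(a_1,\ldots,a_{c-1})+I^{(c-1)!}$ is a quotient of a projective $A$-module of rank $c$. By the Quillen--Suslin theorem, it is therefore generated by $c$ elements.
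\item \textup{(Mohan Kumar \cite{MK})} If, in the situation of \textup{(3)}, $c\geq\dim(A/I)+2$, then $I$ is generated by $c$ elements.
\end{enumerate}
\end{thm}

We will also use the following fact. Suppose $R$ is Cohen--Macaulay, $P$ is projective of rank $2$, and $\fa$ is the image of a linear form $P\to R$. If $V(\fa)$ is empty or has codimension $2$, then the Koszul complex is a resolution of $R/\fa$, and
\begin{equation}
\label{eqn:koszul}
[R/\fa]=1-[P]+[\det P]\quad\text{in }K_0(R).
\end{equation}

\subsection{Thickenings of the zero section}
Let $P$ be a projective $R$-module of rank $c$, and write $\fn\subset\Sym P$ for the ideal generated by $P$.

\begin{defn}
A \emph{thickening of degree $d$ in $P$} is an ideal $J\subset\Sym P$ such that $\fn^d\subset J\subset\fn$, the $R$-module $(\Sym P)/J$ is projective of rank $d$, and the $R$-module
\[
N(J):=J/\fn J
\]
is projective of rank $c$.
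\end{defn}

Since $J$ is a direct summand of the $R$-module $\Sym P$, thickenings are preserved by arbitrary base change, and $N(J)$ commutes with base change. Moreover, $J$ and $R^j$ together generate a thickening of degree $d$ in $P\oplus R^j$, whose associated module is $N(J)\oplus R^j$.

\begin{ex}
\label{ex:curvilinear}
Suppose $P=F\oplus L$ with $L$ invertible, and let $\pi:F\to\bigoplus_{j\geq2}L^j$ be linear. The ideal $J$ generated by $L^d$ and the elements $v-\pi(v)$, $v\in F$, is a thickening of degree $d$. These generators give an isomorphism $F\oplus L^d\cong N(J)$. Indeed, both assertions are clear for $\pi=0$, and the general case follows by applying an automorphism of $\Sym P$ that preserves $\fn$. We call such thickenings \emph{curvilinear}. The case $d=2$ is Ferrand's construction.
\end{ex}

Suppose $A$ is Cohen--Macaulay and $I\subset A$ is lci of codimension $c$. The modules $I^j/I^{j+1}$ are projective over $A/I$, so all the rings $A/I^j$ are Cohen--Macaulay. The next lemma turns a thickening into a multiple structure on $V(I)$.

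\begin{lem}
\label{lem:transplant}
With $A$ and $I$ as above, let $P$ be a projective module over $R=A/I^{d+1}$ lifting $I/I^2$, and let $J$ be a thickening of degree $d$ in $P$. There is an lci ideal $I'$ of codimension $c$ such that $I^d\subset I'\subset I$ and $I'/II'\cong N(J)\otimes_RA/I$.
\end{lem}

\begin{proof}
Lift $P\to I/I^2$ to a map $P\to IR$, which is surjective because $IR$ is nilpotent. It induces a surjection of $R$-algebras $s:\Sym P\to R$ with $s(\fn)=IR$. Let $I'\subset A$ be the preimage of $s(J)$. Then $I^d\subset I'\subset I$. Since $I^{d+1}\subset II'$, the map $s$ induces a surjection
\[
N(J)\otimes_RA/I\longrightarrow I'/II'.
\]
By Nakayama's lemma, $I'$ is generated by $c$ elements at each prime containing it. It has the same radical as $I$, and $A$ is Cohen--Macaulay, so $I'$ is lci of codimension $c$. The displayed map is then a surjection between projective $A/I$-modules of rank $c$, hence an isomorphism.
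\end{proof}

\subsection{The Suslin bundle}
\label{ss:suslin}
Let $B=k[x_1,x_2,y_1,y_2,z]/(x_1y_1+x_2y_2-z(1-z))$, and write $K$ for its field of fractions. The smooth variety $Q_4=\Spec B$ is covered by $U_0=\{z\neq0\}$ and $U_1=\{z\neq1\}$. On $U_0\cap U_1$, put $y_i'=y_i/(z(1-z))$ and consider the Suslin matrix
\[
\alpha:=\alpha_2(x,y')=\begin{pmatrix}x_1&x_2\\-y_2'&y_1'\end{pmatrix}\in SL_2(B_{z(1-z)}).
\]
Let $E$ be the projective $B$-module with basis $X,Y$ over $U_0$ and basis $X',Y'$ over $U_1$, glued by $(X,Y)=(X',Y')\alpha$. Its determinant is trivial. The formulas
\[
X\mapsto x_1,\quad Y\mapsto x_2,\quad X'\mapsto1,\quad Y'\mapsto0
\]
define a linear form $\ell:E\to B$. The image of $\ell$ is the ideal $(x_1,x_2,1-z)$, which defines a plane $\Pi\cong\A^2$ in $Q_4$.

The following two lemmas are standard in substance (compare \cite{Murthy}). We include proofs because we need to control $\psi$ along a curve and to allow non-reduced rings.

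\begin{lem}
\label{lem:cycles}
Let $R$ be a surface algebra, $h\in R$ a nonzerodivisor, and $U\subset Q_4$ a nonempty open set.
\begin{enumerate}[noitemsep,topsep=1pt]
\item Every element of $SK_0(R)$ has the form $-[R/\fa]$, where $\fa$ is lci of codimension $2$ (possibly the unit ideal) and $\fa+(h)=R$.
\item For every such ideal $\fa$ there is a morphism $\psi:\Spec R\to Q_4$ with $\psi(V(h))\subset U$ and $[\psi^*E]-2=-[R/\fa]$. In particular, $[R/\fa]\in SK_0(R)$.
\end{enumerate}
\end{lem}

\begin{proof}
By Theorem \ref{thm:classical}(1), an element of $SK_0(R)$ can be written $[P]-2$, with $P$ of rank $2$ and trivial determinant. Take a general $k$-linear combination of a finite set of generators of $P^\vee$. By a dimension count, its zero scheme is finite and misses $V(h)$, which has dimension $\leq1$. Point (1) follows from \eqref{eqn:koszul}.

For Point (2), choose a $k$-point $(\bar x_1,\bar x_2,\bar y_1,\bar y_2,\bar z)$ of $U$ with $\bar x_1\neq0$. The module $\fa/\fa^2$ is free of rank $2$ over the artinian ring $R/\fa$. By the Chinese remainder theorem, a basis lifts to elements $x_1,x_2\in\fa$ with $x_i\equiv\bar x_i \pmod h$. The ideal $\fa/(x_1,x_2)$ equals its square, so it is generated by an idempotent. Thus there is $z\in R$ with
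\[
\fa=(x_1,x_2,1-z),\qquad z(1-z)\in(x_1,x_2).
\]
Since $x_1$ is a unit modulo $h$, we may add a multiple of $x_1$ to $z$ and assume $z\equiv\bar z\pmod h$. Write $z(1-z)=x_1y_1+x_2y_2$. Adding a multiple of $(x_2,-x_1)$ to $(y_1,y_2)$, we may assume $y_2\equiv\bar y_2\pmod h$, which forces $y_1\equiv\bar y_1\pmod h$. These elements define $\psi$. The image of $\psi^*\ell$ is $\fa$, and \eqref{eqn:koszul} gives the required equality.
\end{proof}

\begin{lem}
\label{lem:divisible}
If $R$ is a surface algebra and the integer $e>0$ is invertible in $k$, then $SK_0(R)$ is $e$-divisible.
\end{lem}

\begin{proof}
Let $\fa$ be as in Lemma \ref{lem:cycles}. By prime avoidance, there is a nonzerodivisor $x\in\fa$ whose class is part of a basis of $\fa/\fa^2$. Then $\fa/(x)$ is an invertible ideal on the affine curve $C=\Spec R/(x)$. Since $H^2_{\text{\'et}}(C,\mu_e)=0$, the Kummer sequence shows that $\Pic(C)$ is $e$-divisible. Every invertible module on $C$ is isomorphic to an invertible ideal, so $\fa/(x)\cong(\fb/(x))^{\otimes e}$ for an invertible ideal $\fb/(x)$. The ideal $\fb\subset R$ is lci of codimension $2$.

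By Theorem \ref{thm:classical}(1), classes in $K_0(C)$ are determined by rank and determinant. Hence $[R/\fa]=e[R/\fb]$ in $K_0(C)$. Pushing forward gives the same equality in $K_0(R)$, and $[R/\fb]\in SK_0(R)$ by Lemma \ref{lem:cycles}(2) with $h=1$.
\end{proof}

\section{A thickening in the Suslin bundle}
\label{s:universal}
Here we prove Theorem \ref{thmintro:universal}. Subsection \ref{ss:reduction} reduces it to the existence of a suitable family of pencils of binary forms, and disposes of positive characteristic. Subsection \ref{ss:hankel} relates pencils of cubics to Hankel matrices. Subsection \ref{ss:clutching} constructs the family in characteristic $0$, assuming an extension statement that is verified by a direct computation in Subsection \ref{ss:technical}.

\subsection{Reduction to a family of pencils}
\label{ss:reduction}
\begin{thm}
\label{thm:universal}
There exist a thickening $J$ of degree $m$ in $E$ and a nonzero element $f\in B$ such that:
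\begin{enumerate}[noitemsep,topsep=1pt]
\item $[N(J)]-2=m([E]-2)$ in $K_0(B)$;
\item in a suitable basis $X_1,Y_1$ of $E_f$, one has $J_f=(X_1-\pi(Y_1),Y_1^m)$ with $\pi\in Y_1^2B_f[Y_1]$.
\end{enumerate}
\end{thm}

We deduce this from the following result.

\begin{prop}
\label{prop:pencil}
There is a direct summand $E'\subset\Sym^qE$, of rank $2$ and with trivial determinant, that has the following properties.
\begin{enumerate}[noitemsep,topsep=1pt]
\item At every point of $Q_4$, the fiber of $E'$ is spanned by two coprime forms.
\item There are $K$-linear maps $\theta_i:E'_K\to\Sym^iE_K$, $1\leq i<q$, such that for every $t\in K^\times$ the image of
\[
\Theta_t:E'_K\longrightarrow\Sym E_K,\qquad \Theta_t(C)=C+\sum_{i=1}^{q-1}t^{q-i}\theta_i(C),
\]
generates a curvilinear thickening of degree $m$ in $E_K$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:universal} assuming Proposition \ref{prop:pencil}]
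Choose a nonzero $t\in B$ that clears the denominators of all the $\theta_i$. Let $J\subset\fn\subset\Sym E$ be the ideal generated by $\Theta_t(E')$. By construction $J_K$ is curvilinear of degree $m$. Spreading out gives Point (2).

The fibers of the graded algebra $(\Sym E)/(E')$ are complete intersections of two forms of degree $q$. They all have the same Hilbert function, with total dimension $q^2=m$. As $B$ is reduced, this algebra is a projective $B$-module of rank $m$. Choose a graded $B$-module complement $W$ to the ideal $(E')$ in $\Sym E$. Since $\Theta_t(C)-C$ has degree $<q$, induction on the degree shows that $W\to(\Sym E)/J$ is surjective. It is bijective after tensoring with $K$, because both sides then have dimension $m$. Since $W$ is torsion free, the map is an isomorphism.

In particular $(\Sym E)/J$ is torsion free, so the inclusion $\fn^m\subset J$ follows from the same inclusion over $K$. The ideal $J$ thus has height $2$ and is locally generated by two elements. Consequently it is lci, and $\Theta_t$ induces $E'\cong N(J)$. This shows that $J$ is a thickening of degree $m$.

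It remains to compute $[E']$. Let $\fa$ be the image of the composite
\[
E'\longrightarrow\Sym^qE\xrightarrow{\ \Sym^q\ell\ }B.
\]
By Proposition \ref{prop:pencil}(1), the support of $B/\fa$ is $\Pi$. The local ring of $Q_4$ at the generic point of $\Pi$ is regular with parameters $x_1,x_2$. In this ring, $\fa$ has two generators whose initial forms are coprime of degree $q$, so its colength is $m$. The class of a coherent sheaf on $\Pi\cong\A^2$ is determined by its rank. By d\'evissage, $[B/\fa]=m[\mathcal O_\Pi]$ in $G_0(B)=K_0(B)$. Applying \eqref{eqn:koszul} to both sides gives $2-[E']=m(2-[E])$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pencil} in characteristic $p>0$]
Let $E'\subset\Sym^pE$ be spanned by the $p$-th powers. It is isomorphic to the Frobenius pullback of $E$, and has basis $X^p,Y^p$ over $U_0$ and $X'^p,Y'^p$ over $U_1$. Put $\theta_1(X^p)=0$, $\theta_1(Y^p)=-X$, and $\theta_i=0$ for $i>1$. The image of $\Theta_t$ generates
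\[
(X^p,\ Y^p-t^{p-1}X)=(X-t^{1-p}Y^p,\ Y^{p^2}).\qedhere
\]
\end{proof}

For the rest of Section \ref{s:universal}, we assume that $k$ has characteristic $0$.

\subsection{Hankel matrices and pencils of cubics}
\label{ss:hankel}
Let $P$ be a projective module of rank $2$ over a $k$-algebra $R$. A linear form $\phi:\Sym^4P\to R$ defines a symmetric bilinear form on $\Sym^2P$, and we call $\phi$ \emph{nondegenerate} if this bilinear form is unimodular. If $P$ has a basis $X,Y$, the \emph{coordinates} of $\phi$ are $a_i=\phi(X^{4-i}Y^i)$, and the Gram matrix is the Hankel matrix
\[
H(a)=\begin{pmatrix}a_0&a_1&a_2\\a_1&a_2&a_3\\a_2&a_3&a_4\end{pmatrix}.
\]
Its determinant is unchanged by a change of basis in $SL_2(R)$. If $a_0=u^2$ and $a_1=uw$, then
\begin{equation}
\label{eqn:det}
\det H(a)=(a_2-w^2)(u^2a_4-a_2^2)-(ua_3-wa_2)^2.
\end{equation}
Write $P_\phi$ for the kernel of the map $\Sym^3P\to P^\vee$ induced by $\phi$. The following lemma is classical apolarity.

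\begin{lem}
\label{lem:apolar}
If $\phi$ is nondegenerate, then $\Sym^3P\to P^\vee$ is surjective. Thus $P_\phi$ is a direct summand of rank $2$. Each of its fibers is spanned by two coprime cubics.
\end{lem}

\begin{proof}
We may assume that $R$ is a field. By nondegeneracy, no nonzero form $D$ of degree $j\in\{1,2\}$ satisfies $\phi(D\cdot\Sym^{4-j}P)=0$. The case $j=1$ gives the surjectivity. Suppose $P_\phi$ has a basis $DD_1,DD_2$, where $D$ has degree $j\in\{1,2\}$ and $D_1,D_2$ are coprime of degree $3-j$. The ideal $(D_1,D_2)$ contains all forms of degree $4-j$. Hence $\phi(D\cdot\Sym^{4-j}P)=0$, which is a contradiction.
\end{proof}

\begin{lem}
\label{lem:deform}
Let $P=KX\oplus KY$. Suppose that the coordinates of $\phi:\Sym^4P\to K$ satisfy
\[
\det H(a)=-\rho^2,\qquad a_0=u^2,\qquad a_0a_2\neq a_1^2
\]
for some $\rho,u\in K^\times$. There are linear maps $\theta_i:P_\phi\to\Sym^iP$, $i=1,2$, such that, for every $t\in K^\times$, the elements $C+t\theta_2(C)+t^2\theta_1(C)$ with $C\in P_\phi$ generate a curvilinear thickening of degree $9$.
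\end{lem}

\begin{proof}
Replacing $X$ by $X/u$ and $\phi$ by $u^2\phi$ multiplies $a_i$ by $u^{i-2}$. It changes neither $P_\phi$ nor $\det H(a)$, so we may assume $a_0=1$. Put $\mu=a_2-a_1^2\neq0$. Replacing $Y$ by $Y+\kappa X$ preserves $\mu$ and adds $\kappa\mu$ to $a_3-a_1a_2-a_1\mu$. We choose $\kappa$ so that the latter quantity equals $\rho$. Writing $\lambda=a_1$ and using \eqref{eqn:det} to find $a_4$, we obtain
\begin{equation}
\label{eqn:normalform}
a=(1,\ \lambda,\ \lambda^2+\mu,\ \lambda^3+2\lambda\mu+\rho,\ \lambda^4+3\lambda^2\mu+\mu^2+2\lambda\rho).
\end{equation}

Consider the ternary cubics
\[
C_1=Z(XZ-Y^2)+\rho X^2Y,\qquad C_2=Y(XZ-Y^2)+\rho X^3.
\]
They satisfy $XC_1-YC_2=(XZ-Y^2)^2$. It follows that their only common zero in ${\mathbb P}^2(\overline K)$ is $[0:0:1]$. By B\'ezout's theorem, it has multiplicity $9$. Let $C_i^t\in K[X,Y]$ be obtained by substituting $Z=t+\mu X+\lambda Y$.

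The line $Z=\mu X+\lambda Y$ misses $[0:0:1]$, so $C_1^0$ and $C_2^0$ are coprime. Explicitly,
\[
\begin{split}
C_2^0&=\rho X^3+\mu X^2Y+\lambda XY^2-Y^3,\\
C_1^0-\lambda C_2^0&=(\mu^2-\lambda\rho)X^3+(\lambda\mu+\rho)X^2Y-\mu XY^2.
\end{split}
\]
Substituting \eqref{eqn:normalform} shows that $\phi$ kills the products of these two cubics with $X$ and with $Y$. Therefore $C_1^0,C_2^0$ is a basis of $P_\phi$, and we can define $\theta_1,\theta_2$ by
\[
C_i^t=C_i^0+t\theta_2(C_i^0)+t^2\theta_1(C_i^0).
\]
For $t\neq0$, the substitution identifies $\A^2$ with the complement of the line above. Thus $(C_1^t,C_2^t)$ is supported at the origin and has colength $9$. The linear part of $C_1^t$ is $t^2X$, so this ideal has the form $(X-\pi(Y),Y^9)$ with $\pi\in Y^2K[Y]$.
\end{proof}

\subsection{Clutching}
\label{ss:clutching}
Fix $r\in k$ with $r^2=2/3$. On a free module with basis $X',Y'$, let $\phi_0$ be the form with coordinates $(0,0,r^2,0,0)$. Its Hankel determinant is $-r^6$. For $g=(g_{ij})\in SL_2$, set
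\[
u=2g_{11}g_{21},\qquad v=-2g_{12}g_{22},\qquad w=g_{11}g_{22}+g_{12}g_{21},
\]
so that $w^2+uv=1$. If $(X,Y)=(X',Y')g$, then $\phi_0((X+TY)^4)=(u+2wT-vT^2)^2$. The coordinates of $\phi_0$ in the basis $X,Y$ are therefore
\begin{equation}
\label{eqn:orbit}
(u^2,\ uw,\ r^2-uv,\ -vw,\ v^2).
\end{equation}
Write $M_2\cong\A^4$ for the space of all $2\times2$ matrices.

\begin{prop}
\label{prop:extension}
There is a morphism $\Phi=(a_0,\ldots,a_4):M_2\to\A^5$ whose restriction to $SL_2$ is \eqref{eqn:orbit}, such that $\det H(a)=-r^6$ and $a_0$ is a square in $k[M_2]$.
\end{prop}

We postpone the proof to Subsection \ref{ss:technical}.

\begin{proof}[Proof of Proposition \ref{prop:pencil} in characteristic $0$]
We use the notation of Subsection \ref{ss:suslin}, and regard $\phi_0$ as a form on $\Sym^4E$ over $U_1$. Let $\alpha(T)$ be obtained from $\alpha$ by multiplying the second row by $1-T$. Let $\phi(T)$ be the form whose coordinates in the basis $X,Y$ are $\Phi(\alpha(T))$. Since $\alpha(0)=\alpha$ lies in $SL_2$, we have
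\[
\phi(T)=\phi_0+\sum_{j\geq1}T^j\phi_j,
\]
where the finitely many nonzero $\phi_j$ are linear forms on $\Sym^4E$ over $U_0\cap U_1$.

For any $e\geq1$, the matrix $\alpha(z^e)$ is regular on $U_0$, because $1-z$ divides $1-z^e$. Hence $\phi(z^e)$ is regular on $U_0$. For large $e$, all the forms $z^e\phi_j$ are regular on $U_1$, and then so is $\phi(z^e)$. We obtain a linear form
\[
\phi=\phi(z^e):\Sym^4E\longrightarrow B.
\]
Its Hankel determinant is $-r^6$ in the basis $X,Y$. The same holds in the basis $X',Y'$, since $\det\alpha=1$. So $\phi$ is nondegenerate. Put $E'=E_\phi$. Lemma \ref{lem:apolar} gives Point (1) of Proposition \ref{prop:pencil}, and the exact sequence
\[
0\longrightarrow E'\longrightarrow\Sym^3E\longrightarrow E^\vee\longrightarrow0
\]
shows that $\det E'$ is trivial.

Finally, evaluate $a_0(a_0a_2-a_1^2)$ at $\alpha(T)$. The result is a polynomial in $K[T]$. By \eqref{eqn:orbit}, its constant term is $-u^4/3$ with $u=-2x_1y_2'\neq0$. It is therefore nonzero at $T=z^e$ for all large $e$. For such $e$, Lemma \ref{lem:deform} applies to $\phi$ over $K$, with $\rho=r^3$, and gives Point (2).
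\end{proof}

\begin{rem}
The following observation is not used in the proofs, but it explains the choice of cubics. The analog of \eqref{eqn:orbit} for forms of degree $d$ is a map from $Q_3=SL_2$ to invertible symmetric $d\times d$ matrices, given by the action of $\Sym^{d-1}(g)$ on a fixed matrix. As in \cite{AF}, such a map has a degree in Hermitian K-theory. Here it lies in $\widetilde{GW}{}^1_1(Q_3)\cong\Z/2$, which is generated by the hyperbolic image of $\alpha_2$. The degree is the Dynkin index $\binom{d+1}{3}$ of $\Sym^{d-1}$ modulo $2$, and it must vanish if the map extends to $\A^4$. This excludes $d=2$ but allows $d=3$.
\end{rem}

\subsection{An explicit extension: proof of Proposition \ref{prop:extension}}
\label{ss:technical}
We first parametrize some Hankel matrices of determinant $-r^6$ by the solutions of one equation.

\begin{lem}
\label{lem:formula}
Let $u,w,s,t_1,t_2,t_3$ be elements of a $k$-algebra, and set
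\[
\sigma=t_1(s^2+2r^2)+ut_2,\qquad\epsilon=2rt_1(s+r)+ut_3.
\]
Suppose that
\begin{equation}
\label{eqn:constraint}
s(w-r)-r^2=u\sigma.
\end{equation}
Then $\det H(a)=-r^6$, where
\begin{equation}
\label{eqn:formula}
\begin{gathered}
a_0=u^2,\qquad a_1=uw,\qquad a_2=r^2+u\epsilon,\qquad a_3=(s+w)\epsilon-(w+r)\sigma,\\
a_4=\epsilon^2-\sigma^2+(s^2+2r^2)t_3-2r(s+r)t_2.
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
Put $b=a_2-w^2$. By \eqref{eqn:constraint},
\[
wa_2+sb+r^3=(s+w)u\epsilon-(w+r)\bigl(s(w-r)-r^2\bigr)=ua_3.
\]
Using \eqref{eqn:constraint} in the form $sw=r(s+r)+u\sigma$, we also find
\[
\begin{split}
a_2^2+s^2b+2r^3s&=r^2(s+r)^2-s^2w^2+u\epsilon(s^2+2r^2+u\epsilon)\\
&=u^2(\epsilon^2-\sigma^2)+u\bigl((s^2+2r^2)\epsilon-2r(s+r)\sigma\bigr)=u^2a_4.
\end{split}
\]
Now \eqref{eqn:det} gives $\det H(a)=b(s^2b+2r^3s)-(sb+r^3)^2=-r^6$.
\end{proof}

\begin{lem}
\label{lem:onSL2}
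In $k[SL_2]$, let $u,v,w$ be as in Subsection \ref{ss:clutching}, and set
\[
s=2(w+r),\qquad t_1=\frac{v(2w-3r)}{4r},\qquad t_2=4v^2+4vt_1,\qquad t_3=2v^2.
\]
Then \eqref{eqn:constraint} holds, and \eqref{eqn:formula} coincides with \eqref{eqn:orbit}.
\end{lem}

\begin{proof}
From $3r^2=2$ and $w^2=1-uv$ we get
\[
2rt_1(s+r)=-v-2uv^2,\qquad s^2+2r^2=4r(s+r)-4uv.
\]
Hence $\epsilon=-v$ and $\sigma=-2v$. Equation \eqref{eqn:constraint} holds because $s(w-r)-r^2=2w^2-2=-2uv$. The values $a_2=r^2-uv$ and $a_3=-vw$ follow at once. Lastly,
\[
\begin{split}
a_4&=-3v^2+2v^2\bigl(4r(s+r)-4uv\bigr)-2r(s+r)(4v^2+4vt_1)\\
&=-3v^2-8uv^3+4v(v+2uv^2)=v^2.\qedhere
\end{split}
\]
\end{proof}

\begin{lem}
\label{lem:row}
The pair $(u,s)$ of Lemma \ref{lem:onSL2} lifts to a unimodular pair over $k[M_2]$.
\end{lem}

\begin{proof}
Let $D=\operatorname{diag}(r+1,r-1)\in GL_2(k)$. For $g\in SL_2$, the first column of $g^{-1}Dg$ is $(w+r,-u)^t=(s/2,-u)^t$. It therefore suffices to lift $g^{-1}Dg$ to $GL_2(k[M_2])$.

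The matrix $D$ is a nonzero scalar times a product of elementary matrices $1+N$ over $k$. Let $g^*$ denote the adjugate of the generic matrix $g\in M_2$. Since $N$ has trace and determinant zero, so does $g^*Ng$. Thus $1+g^*Ng$ lies in $SL_2(k[M_2])$, and it lifts $g^{-1}(1+N)g$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:extension}]
Lift the elements of Lemma \ref{lem:onSL2} to $k[M_2]$, using Lemma \ref{lem:row} for $u,s$ and choosing the lifts of $w,t_1,t_2,t_3$ arbitrarily. Equation \eqref{eqn:constraint} can be written
\[
sw-u^2t_2=rs+r^2+ut_1(s^2+2r^2),
\]
and it holds modulo $\det g-1$. The right side involves neither $w$ nor $t_2$, and $(s,u^2)$ is the unit ideal. We can therefore change $w$ and $t_2$ by multiples of $\det g-1$ so that the equation holds in $k[M_2]$. Define $\Phi$ by \eqref{eqn:formula}. Lemmas \ref{lem:formula} and \ref{lem:onSL2} show that it has the required properties.
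\end{proof}

This completes the proof of Theorem \ref{thm:universal}.

\section{Applications}
\label{s:applications}
We return to arbitrary characteristic. In Subsection \ref{ss:gluing}, we pull the thickening of Theorem \ref{thm:universal} back to a surface and glue it to a curvilinear one. Theorem \ref{thmintro:prescribe} is deduced in Subsection \ref{ss:prescribe}, and codimension $2$ is treated in Subsection \ref{ss:codimtwo}. The proof of Theorem \ref{thmintro:main} is completed in Subsection \ref{ss:main}.

\subsection{Thickenings over surfaces}
\label{ss:gluing}
The next result extends Example \ref{ex:curvilinear} to the case where $P$ and $F\oplus L$ only have the same rank and determinant.

\begin{thm}
\label{thm:gluing}
Let $R$ be a surface algebra and $c\geq2$. Let $P$, $F$, $L$ be projective $R$-modules of ranks $c$, $c-1$, $1$, such that $\xi:=[P]-[F]-[L]$ lies in $SK_0(R)$. There is a thickening $J'$ of degree $m$ in $P$ with
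\[
[N(J')]=[F]+[L^m]+m\xi.
\]
\end{thm}

\begin{proof}
The total ring of fractions of $R$ is artinian, so $F_h$ and $L_h$ are free for some nonzerodivisor $h$. Clearing denominators, we identify $L$ with an ideal of $R$ and $F$ with a submodule of $R^{c-1}$, in such a way that both inclusions become equalities over $R_h$. The ideal $L^m$ contains a power of $h$. After multiplying the second inclusion by that power, we may assume
\begin{equation}
\label{eqn:deep}
F\subset L^m\cdot R^{c-1}.
\end{equation}

Take $J$ and $f$ as in Theorem \ref{thm:universal}. By Lemma \ref{lem:cycles}, there is a morphism $\psi:\Spec R\to Q_4$ with $[\psi^*E]-2=\xi$ that maps $V(h)$ into $\{f\neq0\}$. Writing $f$ also for its pullback, we have $(f,h)=R$. Put $M=\psi^*E\oplus R^{c-2}$, and let $J_M$ be the thickening in $M$ generated by $\psi^*J$ and $R^{c-2}$. Then
\begin{equation}
\label{eqn:classesM}
[M]=c+\xi,\qquad[N(J_M)]=c+m\xi.
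\end{equation}
Moreover, $M_f$ has a basis $X_1,\ldots,X_{c-1},Y$ in which
\[
(J_M)_f=(X_1-\pi(Y),X_2,\ldots,X_{c-1},Y^m),\qquad\pi\in Y^2R_f[Y].
\]

Use this basis to regard $F_f\oplus L_f$ as a submodule of $M_f$. It coincides with $M$ over $R_{fh}$. Hence there is a projective submodule $P'\subset M$ with
\[
P'_h=M_h,\qquad P'_f=F_f\oplus L_f.
\]
The map $\Sym P'\to\Sym M$ is injective, since it is an isomorphism after inverting the nonzerodivisor $h$. For $v=\sum v_iX_i\in F_f$, condition \eqref{eqn:deep} gives $v_1\in L^m_f$. We may assume $\deg\pi<m$, and then $v_1\pi(Y)$ lies in $\bigoplus_{j\geq2}L_f^jY^j$. So $L_f^mY^m$ and the elements
\[
v-v_1\pi(Y),\qquad v\in F_f,
\]
generate a curvilinear thickening of degree $m$ in $P'_f$. This thickening agrees with $J_M$ over $R_{fh}$. It therefore glues with $(J_M)_h$ to a thickening $J'$ of degree $m$ in $P'$, and $J'\subset J_M$.

Consider the two maps $P'\to M$ and $N(J')\to N(J_M)$. Both are isomorphisms over $R_h$. Over $R_f$, the generators above identify them with the localizations of the inclusions
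\[
F\oplus L\subset R^{c-1}\oplus R\qquad\text{and}\qquad F\oplus L^m\subset R^{c-1}\oplus R.
\]
A module killed by a power of $h$ is unchanged by inverting $f$. Thus our two maps are injective and have the same cokernels as these two inclusions. Together with \eqref{eqn:classesM}, this gives
\[
[P']=\xi+[F]+[L]=[P],\qquad[N(J')]=m\xi+[F]+[L^m].
\]
Finally, $P'\cong P$ by Theorem \ref{thm:classical}(2).
\end{proof}

\subsection{Prescribing the conormal module}
\label{ss:prescribe}
\begin{thm}
\label{thm:prescribe}
Let $A$ be a finitely generated Cohen--Macaulay $k$-algebra. Let $I\subset A$ be lci of codimension $c\geq3$, with $A/I$ of pure dimension $2$. For every projective $A/I$-module $W$ of rank $c$, there is an lci ideal $I'$ of codimension $c$ with $I^{2m}\subset I'\subset I$ and $I'/II'\cong W$.
\end{thm}

\begin{proof}
Put $N=I/I^2$ and $L=\det W\otimes(\det N)^{-1}$. Theorem \ref{thm:classical}(1), applied to $N\otimes L^{-1}$, gives a decomposition $N\cong F_0\oplus L$. By Example \ref{ex:curvilinear} and Lemma \ref{lem:transplant}, there is an lci ideal $I_1$ with $I^2\subset I_1\subset I$ and $I_1/II_1\cong F_0\oplus L^2$. This module has the same determinant as $W$.

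The ring $R=A/I_1^{m+1}$ is a surface algebra. Let $P$ be a projective $R$-module lifting $I_1/I_1^2$. Then $[W]-[P]\in SK_0(R)$, so Lemma \ref{lem:divisible} provides $\xi\in SK_0(R)$ with
\[
(m-1)\xi=[W]-[P].
\]
Since $c-1\geq2$, Theorem \ref{thm:classical}(1) gives a projective module $F$ of rank $c-1$ with $[F]=[P]-1-\xi$. Apply Theorem \ref{thm:gluing} to $P$, $F$ and the invertible module $R$. We obtain a thickening $J'$ with
\[
[N(J')]=[P]+(m-1)\xi=[W].
\]
By Theorem \ref{thm:classical}(2), $N(J')$ lifts $W$. Lemma \ref{lem:transplant}, applied to $I_1$ and $J'$, produces the required ideal.
\end{proof}

\subsection{Surfaces in $\A^4$}
\label{ss:codimtwo}
In codimension $2$, the conormal module cannot be prescribed freely, because of the following well-known fact.

\begin{lem}
\label{lem:selfintersection}
If $I\subset A=k[T_1,\ldots,T_4]$ is lci of codimension $2$ and $N=I/I^2$, then $N\cong A/I\oplus\det N$.
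\end{lem}

\begin{proof}
The class $[A/I]\in K_0(A)=\Z$ has rank $0$, so it vanishes. Since $\operatorname{Tor}_i^A(A/I,A/I)\cong\Lambda^iN$, its pullback to $K_0(A/I)$ is $1-[N]+[\det N]$. We conclude by Theorem \ref{thm:classical}(2).
\end{proof}

\begin{prop}
\label{prop:codimtwo}
If $I\subset A=k[T_1,\ldots,T_4]$ is lci of codimension $2$, then there is an lci ideal $I'$ of codimension $2$ such that $I^{m(m-1)}\subset I'\subset I$ and $I'/I'^2$ is free.
\end{prop}

\begin{proof}
Put $\Lambda=\det(I/I^2)$. By Lemma \ref{lem:selfintersection}, $I/I^2\cong A/I\oplus\Lambda$. Example \ref{ex:curvilinear} with $d=m-1$ and Lemma \ref{lem:transplant} give an lci ideal $I_1$ with $I^{m-1}\subset I_1\subset I$, whose conormal module has determinant $\Lambda^{m-1}$.

Let $P$ be a projective module lifting $I_1/I_1^2$ to the surface algebra $A/I_1^{m+1}$. Apply Theorem \ref{thm:gluing} with $F=\Lambda^m$ and $L=\Lambda^{-1}$. The resulting thickening $J'$ satisfies
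\[
\det N(J')\cong\Lambda^m\otimes\Lambda^{-m},
\]
which is trivial. Lemma \ref{lem:transplant} yields an lci ideal $I'$ with $I_1^m\subset I'\subset I_1$, whose conormal module has trivial determinant. This module is free by Lemma \ref{lem:selfintersection}.
\end{proof}

\subsection{Set-theoretic complete intersections}
\label{ss:main}
\begin{thm}
\label{thm:main}
Let $I\subset k[T_1,\ldots,T_n]$ be lci of codimension $n-2$. There are $f_1,\ldots,f_{n-2}\in I$ with $\sqrt{(f_1,\ldots,f_{n-2})}=\sqrt I$. If $k$ has characteristic $0$, they can be chosen so that $I^{72}\subset(f_1,\ldots,f_{n-2})$.
\end{thm}

\begin{proof}
Put $c=n-2$. For $c\leq1$, the ideal $I$ is zero or principal, so assume $c\geq2$. There is an lci ideal $I'\subset I$ of codimension $c$, with the same radical as $I$, such that $I'/I'^2$ is free of rank $c$. For $c=2$ this is Proposition \ref{prop:codimtwo}, and for $c\geq3$ it is Theorem \ref{thm:prescribe} with $W$ free. Write $I'=(a_1,\ldots,a_c)+I'^2$. By Theorem \ref{thm:classical}(3), the ideal
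\[
(a_1,\ldots,a_{c-1})+I'^{\,(c-1)!}
\]
is generated by $c$ elements. It is contained in $I$ and has the same radical, which proves the first assertion.

In characteristic $0$ we have $m=9$. For $c=2$, the displayed ideal is $I'$, which contains $I^{72}$. For $c=3$, it contains $I'^2\supset I^{36}$. For $c\geq4$, the ideal $I'\supset I^{18}$ is itself generated by $c$ elements, by Theorem \ref{thm:classical}(4).
\end{proof}

\end{document}
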